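\documentclass{article}
\usepackage{amsthm, amsmath, amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{On the size-Ramsey number of hyperfinite hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $r$-color size-Ramsey number $\hat R(\cG,r)$ of a $k$-uniform hypergraph $\cG$ is the least number of edges in a $k$-uniform hypergraph that contains a monochromatic copy of $\cG$ however its edges are $r$-colored. Lu and Wang bounded it by $O((n\log n)^{k/2})$ for the tight path on $n$ vertices, and Letzter, Pokrovskiy and Yepremyan obtained linear bounds for tight paths and other tree-like hypergraphs. We prove that $\hat R(\cG,r)\le n^{1+o(1)}$ for all fixed $k,r\ge2$ and all $n$-vertex members of any hyperfinite family of bounded degree, even if the copy is required to be induced. This covers every bounded-degree family with strongly sublinear separators or with subexponential growth. In this generality the bound cannot be improved to $O(n)$. For hypergraphs whose shadows exclude a fixed minor, the non-induced bound persists up to maximum degree $n^{o(1)}$.
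\end{abstract}

\section{Introduction}

For graphs $G$ and $H$, write $H\to(G)_r$ if the edges of $H$ cannot be colored with $r$ colors without creating a monochromatic copy of $G$. The {\em size-Ramsey number} of $G$, introduced by Erd\H{o}s, Faudree, Rousseau and Schelp \cite{EFRS}, is
\[\hat R(G,r)=\min\{|E(H)|: H\to(G)_r\}.\]
Requiring the monochromatic copy to be an induced subgraph of $H$ gives the {\em induced size-Ramsey number} $\hat R_{\rm ind}(G,r)\ge\hat R(G,r)$. We omit $r$ when $r=2$.

Beck \cite{Beck} proved that $\hat R(P_n)=O(n)$. Linear bounds followed for bounded-degree trees \cite{FP}, for cycles \cite{HKL}, and for graphs of bounded degree and bounded treewidth \cite{KLWY,Berger}, also in the induced setting \cite{HS}. R\"odl and Szemer\'edi \cite{RS} showed that bounded degree alone does not give a linear bound. They conjectured that $n^{1+\eps}$ edges are sometimes needed, for a fixed $\eps>0$. This is open \cite{Conlon}, the best lower bound being $ne^{c\sqrt{\log n}}$, due to Tikhomirov \cite{Tik}. A basic problem is therefore to decide which graphs have size-Ramsey number $n^{1+o(1)}$. Dragani\'c, Krivelevich and Nenadov \cite{DKN} showed that bounded-degree graphs acquire this property when each edge is subdivided a growing number of times. For the square grid, Conlon, Nenadov and Truji\'c \cite{CNT} proved the bound $O(n^{5/4})$. Dragani\'c, Kaufmann, Munh\'a Correia, Petrova and Steiner \cite{DKMPS} proved the bound $n^{1+\theta(1-1/\Delta)+o(1)}$ for graphs of maximum degree $\Delta$ and treewidth $n^\theta$.

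The same definitions make sense for $k$-uniform hypergraphs, or {\em $k$-graphs}. Their study was begun by Dudek, La Fleur, Mubayi and R\"odl \cite{DFMR}, who asked in particular about the tight path on $n$ vertices. Lu and Wang \cite{LW} improved their bound for it to $O(r^k(n\log n)^{k/2})$. A linear bound was proved for $k=3$ and $r=2$ by Han, Kohayakawa, Letzter, Mota and Parczyk \cite{HKLMP}, and in general by Letzter, Pokrovskiy and Yepremyan \cite{LPY1,LPY2}. The latter work also covers powers of bounded-degree trees and of subdivisions of logarithmic length. Beyond such hypergraphs, the best bounds that we know of for $k\ge3$ have the form $n^{k-c}$, where $c>0$ depends on $k$ and the maximum degree \cite{ABM}.

All of the examples with linear or almost linear bounds above fall into pieces of bounded size after a small fraction of their vertices is deleted. We show that this property is sufficient. The {\em shadow} $\partial\cG$ of a $k$-graph $\cG$ is the graph on $V(\cG)$ in which two vertices are adjacent if they lie in a common edge. A family $\cF$ of $k$-graphs is {\em hyperfinite} if for every $\delta>0$ there is an $s$ with the following property: for every $\cG\in\cF$ and every $U\subseteq V(\cG)$, one can delete at most $\delta|U|$ vertices from $(\partial\cG)[U]$ so that each remaining component has at most $s$ vertices.

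\begin{theorem}\label{main}
Let $k,r\ge2$, and let $\cF$ be a hyperfinite family of $k$-graphs of bounded maximum degree. Then every $\cG\in\cF$ on $n$ vertices satisfies
\[\hat R(\cG,r)\le\hat R_{\rm ind}(\cG,r)\le n^{1+o(1)}.\]
Moreover, there is a single $k$-graph with at most $n^{1+o(1)}$ edges such that, in every $r$-coloring of it, one color contains induced copies of all $n$-vertex members of $\cF$.
\end{theorem}

By the usual recursion \cite{LT}, a family is hyperfinite if every $x$-vertex subgraph of one of its shadows has a balanced separator of size $O(x/\log^{1+c}x)$, for a fixed $c>0$. Theorem \ref{main} therefore applies to all bounded-degree families with strongly sublinear separators. For graphs in such a family it lowers the exponent in \cite{DKMPS} to $1$. It also applies to bounded-degree triangulations of a fixed surface, to families of uniformly subexponential growth, and to hypergraphs whose shadows lie in a product of a fixed number of bounded-degree trees. As far as we know, the induced statement is new even for $3$-uniform tight paths.

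Under a stronger structural assumption the degrees may grow. The two notions in the next theorem are recalled in Section \ref{sec:degree}. Planar graphs, and more generally all proper minor-closed classes, have both properties \cite{Zhu,Bonamy}.

\begin{theorem}\label{degree}
Let $k,r\ge2$ and $\eps>0$, and let $\cC$ be a class of graphs with bounded expansion and finite asymptotic dimension. There is a constant $C$ such that, for all $\Delta\ge2$, every $n$-vertex $k$-graph $\cG$ with $\partial\cG\in\cC$ and maximum degree at most $\Delta$ satisfies
\[\hat R(\cG,r)\le\Delta^Cn^{1+\eps}.\]
\end{theorem}

Some trees of maximum degree $\Delta$ have size-Ramsey number $\Omega(\Delta n)$ \cite{Beck2}. Hence the largest size-Ramsey number of an $n$-vertex planar graph of maximum degree $\Delta\ge2$ is $n^{1+o(1)}$ if and only if $\Delta=n^{o(1)}$.

Our method does not recover the linear bounds of \cite{LPY1,LPY2}. In the generality of Theorem \ref{main}, however, a linear bound is false.

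\begin{theorem}\label{lower}
For every $k\ge2$ there is a hyperfinite family of $k$-graphs of maximum degree $3$ on which $\hat R(\cG)/|V(\cG)|$ is unbounded.
\end{theorem}

\section{Proof of Theorem \ref{main}}

As in \cite{DFMR,LW}, we pass to a popular color and then use only a density assumption. Our host is algebraic rather than random. Its vertices are subspaces of $\F_q^N$ of nearly equal dimensions, and its edges are chains of such subspaces. We cover $\cG$ by many overlapping pieces of bounded size, assign a vector to each piece, and send each vertex, roughly speaking, to the span of the vectors of the pieces that contain it. Adjacent vertices lie in almost the same pieces, which is why a sparse host suffices.

The key step is Proposition \ref{apartment}. It turns a dense set of chains in this sparse host into a dense set of tuples of vectors. Its proof adapts the folding argument that Conlon and Lee \cite{CL} used for reflection graphs. Proposition \ref{extension} is a form of dependent random choice, close to the simultaneous version of Fox, Sankar, Simkin, Tidor and Zhou \cite{FSSTZ}. Proposition \ref{address} says that hyperfinite families of bounded degree have Yu's Property A \cite{Yu}. This is due to Elek \cite{Elek} (see also Dvo\v{r}\'ak \cite{Dvorak}), and we include a short proof. Locating a vertex by several decompositions of the graph at once is also the idea behind the universal graphs of Alon and Capalbo \cite{AC}.

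We use two results without proof. The first is a standard form of the local lemma (see \cite{AS}).
\begin{quotation}\it
Consider finitely many events, each determined by some of a collection of independent random variables. Suppose that, for each event, the probabilities of the events that share a variable with it (itself included) sum to at most $1/4$. Then with positive probability none of the events occurs.
\end{quotation}
The second is the theorem of Ne\v{s}et\v{r}il and R\"odl \cite{NR} and of Abramson and Harrington \cite{AH}. A hypergraph is {\em ordered} if its vertex set is linearly ordered.
\begin{quotation}\it
For every ordered $k$-graph $\cT$ and every $r$ there is an ordered $k$-graph $\cT^*$ such that every $r$-coloring of the edges of $\cT^*$ contains a monochromatic, induced, order-preserving copy of $\cT$.
\end{quotation}

Adjacency and distance in a hypergraph always refer to its shadow, and $q$ is always a prime. A {\em flag} of $\F_q^N$ is a chain of subspaces with one member of each dimension $0,1,\dots,N$. An ordered basis {\em generates} the flag formed by the spans of its initial segments. The {\em density} of a subset of a finite set is the fraction of the elements that it contains.

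\begin{proposition}\label{apartment}
For all $N\ge2$ and $\alpha>0$ there is $\beta>0$ such that the following holds for all sufficiently large $q$. If $\cA$ is a set of flags of $\F_q^N$ of density at least $\alpha$, then at least $\beta q^{N^2}$ tuples $(z_1,\dots,z_N)\in(\F_q^N)^N$ are bases all of whose $N!$ orderings generate flags in $\cA$.
\end{proposition}

\begin{proof}
Let $(z_1,\dots,z_N)$ be a uniformly random ordered basis. Each ordering of $[N]$ reorders this basis and so gives a flag. For a set $\Sigma$ of orderings, let $p(\Sigma)$ be the probability that all members of $\Sigma$ give flags in $\cA$. If ${\rm id}$ is the natural ordering, then $p(\{{\rm id}\})\ge\alpha$.

For $1\le i<N$, let $f_i$ be the map on orderings that interchanges the symbols $i$ and $i+1$ if $i+1$ comes first, and otherwise does nothing. We claim that
\begin{equation}\label{eq:fold}
p\big(f_i^{-1}(\Sigma)\big)\ge p(\Sigma)^2-1/q.
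\end{equation}
Let $\Sigma'$ consist of the members of $\Sigma$ in which $i$ precedes $i+1$. Then $f_i^{-1}(\Sigma)$ consists of $\Sigma'$ and its image under the interchange of $i$ and $i+1$.

Condition on the vectors $z_j$ for $j\ne i,i+1$ and on the plane $P=\langle z_i,z_{i+1}\rangle$. Then $(\langle z_i\rangle,\langle z_{i+1}\rangle)$ is a uniformly random pair of distinct lines among the $q+1$ lines through the origin in $P$. An initial segment of a member of $\Sigma'$ contains neither of $i,i+1$, or both, or only $i$. So the flags given by $\Sigma'$ now depend only on the line $\langle z_i\rangle$. Call a line of $P$ {\em suitable} if, when it is taken as $\langle z_i\rangle$, all these flags lie in $\cA$. If $\theta$ is the density of suitable lines, then ${\rm E}[\theta]=p(\Sigma')\ge p(\Sigma)$. All members of $f_i^{-1}(\Sigma)$ give flags in $\cA$ exactly when both $\langle z_i\rangle$ and $\langle z_{i+1}\rangle$ are suitable. This has conditional probability
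\[\theta\cdot\frac{\theta(q+1)-1}{q}\ge\theta^2-\frac1q,\]
and \eqref{eq:fold} follows from the Cauchy--Schwarz inequality.

Encode an ordering by listing the positions of the symbols $1,\dots,N$. Then $f_i$ sorts the $i$th and $(i+1)$st entries of the list. By bubble sort, a fixed composition of $\binom N2$ of the maps $f_i$ sends every ordering to ${\rm id}$. Thus the set of all orderings arises from $\{{\rm id}\}$ by taking $\binom N2$ successive preimages. By \eqref{eq:fold}, all orderings give flags in $\cA$ with probability at least $\alpha^{2^{\binom N2}}-o(1)$ as $q\to\infty$. Since $(1-o(1))q^{N^2}$ tuples are bases, the proposition follows.
\end{proof}

A {\em partial tuple} of $Z_1\times\dots\times Z_N$ is a choice of entries $z_i\in Z_i$ for some of the indices $i$.

\begin{proposition}\label{extension}
For all positive integers $N,M$ and all $\beta,\eta>0$, the following holds for sufficiently large $Q$. Let $Z_1,\dots,Z_N$ be nonempty sets of size at most $Q$, and let $\cB\subseteq Z_1\times\dots\times Z_N$ have density at least $\beta$. Then some partial tuples can be declared {\em good} in such a way that:
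\begin{enumerate}[(i)]
\item The empty tuple is good, and every good tuple extends to a member of $\cB$.
\item For every $i$ and every collection of at most $M$ good tuples with no $i$th entry, at least $Q^{-\eta}|Z_i|$ elements of $Z_i$ extend all of them to good tuples.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $h=\lceil(NM+1)/\eta\rceil$. For each $i$, let $Y_i$ be the set of values of $h$ uniformly random elements of $Z_i$, all choices being independent. The {\em box} of a partial tuple $z$ is the product set whose $j$th factor is $Y_j\cup\{z_j\}$ if $z$ has a $j$th entry, and $Y_j$ otherwise. Call $z$ good if its box is contained in $\cB$. By Jensen's inequality, applied once in each coordinate, $Y_1\times\dots\times Y_N\subseteq\cB$ with probability at least $\beta^{h^N}$. In that case $(i)$ holds.

Fix $i$ and at most $M$ partial tuples with no $i$th entry. Let $E$ be the set of $y\in Z_i$ such that each of their boxes lies in $\cB$ after its $i$th factor is replaced by $\{y\}$. The set $E$ does not depend on $Y_i$. If the tuples are all good, then $Y_i\subseteq E$, and every element of $E$ extends all of them to good tuples. The probability that $Y_i\subseteq E$ and $|E|<Q^{-\eta}|Z_i|$ is at most $Q^{-\eta h}$. So $(ii)$ fails with probability at most $N(Q+1)^{NM}Q^{-\eta h}$, which is less than $\beta^{h^N}$ for large $Q$.
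\end{proof}

We will use Proposition \ref{extension} through the following {\em greedy algorithm}. Let $X$ be a finite ordered set, partitioned into classes $X_1,\dots,X_N$. Certain subsets of $X$, each with at most one element in every class, are called {\em constraints}. Two elements are {\em linked} if they lie in a common constraint. Suppose that every element is linked to at most $\log_2M$ earlier ones. Go through $X$ in order, giving each $x\in X_i$ a value $z_x\in Z_i$ so that the values assigned so far on every constraint form a good tuple. When we reach $x$, the constraints containing it carry at most $M$ different partial tuples, so at least $Q^{-\eta}|Z_i|$ values are available.

If each value is chosen uniformly from the available ones, then any given value is chosen with conditional probability at most $Q^\eta/|Z_i|$. Hence every event $\mathcal E$ determined by the values on a set $Y\subseteq X$ satisfies
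\begin{equation}\label{eq:spread}
\Pr(\mathcal E)\le Q^{\eta|Y|}\,{\Pr}_0(\mathcal E),
\end{equation}
where $\Pr_0$ refers to independent, uniformly distributed values.

\begin{proposition}\label{address}
Let $\cF$ be a hyperfinite family whose shadows have maximum degree at most $D\ge1$, and let $g$ be a positive integer. There are positive integers $w$ and $s$ such that every $\cG\in\cF$ has finite sets $A(v)$, $v\in V(\cG)$, satisfying the following:
\begin{enumerate}[(i)]
\item $(g-1)w\le|A(v)|\le gw$ for every $v$.
\item $|A(u)\setminus A(v)|\le w$ whenever $u$ and $v$ are adjacent.
\item No element belongs to $A(v)$ for more than $s$ vertices $v$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $a=8g$, and let $s$ be given by hyperfiniteness for $\delta=(2D)^{-a}/a$. Call $Z\subseteq V(\cG)$ {\em admissible} if all components of $\partial\cG-Z$ have at most $s$ vertices. We first find a random admissible set that contains each vertex with probability at most $1/(2g)$. By the minimax theorem it suffices to find, for each probability vector $\omega$ on $V(\cG)$, an admissible $Z$ with $\omega(Z)\le1/(2g)$. By continuity we may take $\omega$ to be positive. Let
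\[\omega'(v)=\sum_u\omega(u)(2D)^{-\dist(u,v)}.\]
Then $\omega'\ge\omega$, the total $\omega'$-weight is at most $2$, and the {\em levels} $\lfloor\log_{2D}\omega'(v)\rfloor$ of adjacent vertices differ by at most $1$.

Put into $Z$ the lightest residue class of levels modulo $a$, which has $\omega'$-weight at most $2/a$. The other vertices fall into bands of $a-1$ consecutive levels, with no edges between different bands. Within a band $U$, the weights differ by a factor of at most $(2D)^a$. So we can break $U$ into components of size at most $s$ by putting into $Z$ vertices of total weight at most $\delta(2D)^a\omega'(U)=\omega'(U)/a$. Altogether $\omega(Z)\le4/a=1/(2g)$.

The random set $Z$ gives a random partition of $V(\cG)$ into the components of $\partial\cG-Z$ and the singletons of $Z$. Two adjacent vertices are separated with probability at most $1/g$. Let $p_B$ be the probability that the set $B$ is a part. Parts are connected and have at most $s$ vertices, so there is $w=w(D,s)$ such that each vertex lies in at most $w$ sets $B$ with $p_B>0$. Define
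\[A(v)=\{(B,j): v\in B,\ j\in\mathbb Z,\ 1\le j\le gw\,p_B\}.\]
Now $(i)$ follows from $\sum_{B\ni v}p_B=1$, and $(ii)$ from $\sum_{B\ni u,\,B\not\ni v}p_B\le1/g$. Property $(iii)$ holds because $|B|\le s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\eps>0$, and let $D\ge1$ bound the degrees in the shadows. For large $n$ we construct a host with $O(n^{1+\eps})$ edges. All constants depend only on $\cF$, $k$, $r$ and $\eps$.

\medskip\noindent{\em Types.}
Put $t=(D+1)^{D+1}$. For $\cG\in\cF$, choose greedily a proper coloring $c_0:V(\cG)\to[D+1]$ of the shadow, and a coloring $c_1:V(\cG)\to[t]$ in which distinct vertices within distance $D+1$ get distinct colors. The {\em type} of a vertex $v$ is the triple
\[\big(c_0(v),\ c_1(v),\ \{c_1(e): v\in e\in E(\cG)\}\big).\]
Let $\cT$ be the $k$-graph whose vertices are all triples consisting of an element of $[D+1]$, an element of $[t]$ and a family of $k$-subsets of $[t]$. Here $k$ triples form an edge if the set of their second entries belongs to each of their third entries. Order $V(\cT)$ by first entry, breaking ties arbitrarily. The hypergraph $\cT$ does not depend on $\cG$, and it has the following property.
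\begin{quote}
$(*)$ A set $e$ of $k$ vertices, pairwise within distance $D$, is an edge of $\cG$ if and only if their types form an edge of $\cT$.
\end{quote}
The forward implication is immediate. Conversely, if the types form an edge and $v\in e$, then some edge $e'$ containing $v$ has $c_1(e')=c_1(e)$. Every vertex of $e'$ is within distance $D+1$ of every vertex of $e$, so $e'=e$.

\medskip\noindent{\em The host.}
Let $\cT^*$, with ordered vertex set $[b]$, be given by the theorem of \cite{NR,AH}. Put $K=2D+1$ and $g=\lceil2K^b/\eps\rceil$, and take $w,s$ from Proposition \ref{address}. Set
\[m=gw,\qquad d_i=m+K^iw\quad(i\in[b]),\qquad d=d_b,\qquad L=s(D+1)^D.\]
Since $d/m\le1+\eps/2$, we can fix $N\ge Ld+2$ so large that
\[\frac{Nd}{m(N-d)-1}\le1+\eps.\]
Let $q$ be the least prime with $q^{m(N-d)-1}\ge n$.

The vertices of the host $\cH$ are the subspaces of $\F_q^N$ of dimensions $d_1,\dots,d_b$. Its edges are the chains of $k$ subspaces with dimensions $d_{i_1}<\dots<d_{i_k}$ such that $\{i_1,\dots,i_k\}\in E(\cT^*)$. Every such chain is spanned by initial segments of a sequence of $d$ vectors. By Bertrand's postulate,
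\[|E(\cH)|\le2^bq^{Nd}=O(n^{1+\eps}).\]

Consider any $r$-coloring of $\cH$. Each flag of $\F_q^N$ contains a colored copy of $\cT^*$, and hence a monochromatic, induced, order-preserving copy of $\cT$. By the pigeonhole principle there are a color, say blue, an induced order-preserving embedding $\psi:V(\cT)\to[b]$ of $\cT$ in $\cT^*$, and a set $\cA$ of flags of density at least $1/(r2^b)$, such that the copy given by $\psi$ is blue in every flag of $\cA$. Let $\cB\subseteq(\F_q^N)^N$ be the set of bases all of whose orderings generate flags in $\cA$. By Proposition \ref{apartment}, its density is at least a constant $\beta>0$.

\medskip\noindent{\em Nested sets.}
Now let $\cG\in\cF$ have $n$ vertices, and let $i(v)\in[b]$ be the image under $\psi$ of the type of $v$. Call a path in $\partial\cG$ {\em increasing} if $i$ increases along it. Then $c_0$ also increases strictly along it, so it has length at most $D$.

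We define sets $S_v\supseteq A(v)$ with $|S_v|=d_{i(v)}$, in increasing order of $i(v)$. Start with the union of $A(v)$ and the sets $S_u$ for all neighbors $u$ of $v$ with $i(u)<i(v)$. For each such $u$,
\[|S_u\setminus A(v)|\le|S_u|-|A(u)|+|A(u)\setminus A(v)|\le(K^{i(u)}+2)w\le2K^{i(v)-1}w.\]
So the union has at most $m+2DK^{i(v)-1}w<d_{i(v)}$ elements. Complete it to $S_v$ by adding entirely new elements, of which there is at least one.

An element added as new to $S_u$ lies in $S_v$ only if there is an increasing path, possibly of length zero, from $u$ to $v$. Therefore
\begin{equation}\label{eq:nested}
S_u\subseteq S_v\quad\Longleftrightarrow\quad\text{there is an increasing path from $u$ to $v$.}
\end{equation}
Elements are passed on only along increasing paths, so each element of $X=\bigcup_vS_v$ lies in at most $L$ of the sets $S_v$.

\medskip\noindent{\em The embedding.}
Take the sets $S_v$ as constraints. Each element is linked to at most $Ld<N$ others, so we can partition $X$ into classes $X_1,\dots,X_N$, some possibly empty, with linked elements in different classes. Order $X$ class by class. Apply Proposition \ref{extension} to $\cB$ with $Q=q^N$, $M=2^{Ld}$ and $\eta=1/(4Nd)$, and run the greedy algorithm with random choices. Let $W_v$ be the span of $\{z_x:x\in S_v\}$. These vectors extend to a basis in $\cB$, so $\dim W_v=d_{i(v)}$.

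For each ordered pair $(u,v)$ with $S_u\not\subseteq S_v$, call the event $W_u\subseteq W_v$ {\em bad}. It is determined by at most $2d$ values, and it requires $z_x\in W_v$ for all $x\in S_u\setminus S_v$. By \eqref{eq:spread}, its probability is at most
\[q^{1/2}\,q^{-(N-d)|S_u\setminus S_v|}.\]
This is always at most $q^{-1/2}$. If $S_u\cap S_v=\emptyset$, it is at most $q^{1/2-m(N-d)}\le q^{-1/2}/n$. Each set $S_u$ meets at most $Ld$ of the others. Hence the bad events that involve a given vertex have total probability $O(q^{-1/2})$.

We may realize $z_x$ as a function of an independent random variable $\xi_x$ and of the values of the elements linked to $x$ in earlier classes. Then $z_x$ depends only on the variables $\xi_y$ with $y$ at most $N$ links away from $x$. So each $W_v$ depends on $O(1)$ variables, and each variable affects $O(1)$ of the subspaces $W_v$. It follows that the bad events sharing a variable with a given one have total probability $O(q^{-1/2})$. For large $n$ the local lemma gives an outcome in which
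\begin{equation}\label{eq:faithful}
W_u\subseteq W_v\quad\Longleftrightarrow\quad S_u\subseteq S_v.
\end{equation}

We check that $v\mapsto W_v$ is a blue induced copy of $\cG$. By \eqref{eq:nested} and \eqref{eq:faithful} it is injective. Let $\{v_1,\dots,v_k\}$ be an edge of $\cG$, with $i(v_1)<\dots<i(v_k)$. Then $S_{v_1}\subset\dots\subset S_{v_k}$. The vectors on $S_{v_k}$ extend to a basis in $\cB$, and we can order this basis so that each $S_{v_j}$ corresponds to an initial segment. So $W_{v_1},\dots,W_{v_k}$ lie in a flag of $\cA$. By $(*)$ and the choice of $\cA$, they form a blue edge.

Conversely, suppose that $W_{v_1},\dots,W_{v_k}$ form an edge of $\cH$. By \eqref{eq:nested} and \eqref{eq:faithful}, the vertices $v_j$ are pairwise within distance $D$. Their indices $i(v_j)$ form an edge of $\cT^*$. Since $\psi$ is induced, their types form an edge of $\cT$. By $(*)$, they form an edge of $\cG$.

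Neither the host nor the color depends on $\cG$, and $\eps$ was arbitrary. This proves the theorem.
\end{proof}

\section{Proof of Theorem \ref{degree}}\label{sec:degree}

We use the two hypotheses in the following forms. The first is Zhu's characterization \cite{Zhu} of bounded expansion.

In a graph with ordered vertex set, say that $u$ is {\em $R$-reachable} from $v$ if $u$ is the least vertex on some path of length at most $R$ from $v$ to $u$. A class has {\em bounded expansion} if for every $R$ there is a $D_R$ such that each of its graphs has a vertex order in which at most $D_R$ vertices are $R$-reachable from any vertex.

A class has {\em finite asymptotic dimension} if there is an integer $a$ such that for every $R$ there is an $R'\ge R$ with the following property. The vertices of each graph in the class can be partitioned into {\em clusters}, and the clusters into $a$ families, so that two vertices in the same cluster are within distance $R'$, and distinct clusters of the same family are at distance more than $3R$.

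When degrees are large, a set $S_v$ cannot absorb a new element from each neighbor of $v$. We therefore allow many vertices to share a subspace, and separate them by an additional label.

\begin{proof}[Proof of Theorem \ref{degree}]
We may ignore isolated vertices. Since $\Delta\ge2$, we may also assume that $n$ is large. All constants below depend only on $\cC$, $k$, $r$ and $\eps$, and not on $\Delta$.

The order for $R=1$ shows that $\partial\cG$ has a proper coloring with $t=\max\{D_1,k\}$ colors. By Ramsey's theorem there is $b$ such that every $r$-coloring of the complete $k$-graph on $[b]$ contains a monochromatic clique on $t$ vertices. Put $w=a(b+1)$, fix an integer $m>w$ with $(m+bw)/(m-w)\le1+\eps/2$, and set $d_i=m+iw$ for $i\in[b]$, and $d=d_b$.

\medskip\noindent{\em Clusters.}
Take clusters for $R=(a+1)m$, and order the vertices so that at most $D_{6R'}$ vertices are $6R'$-reachable from any vertex. Let $B^+$ be the set of vertices within distance $R'$ of a cluster $B$, and call its least vertex the {\em root} of $B$. Any two vertices of $B^+$ are joined by a path of length at most $3R'$ inside $B^+$. So the root is $3R'$-reachable from every vertex of $B^+$. Merge the clusters that lie in the same family and have the same root. This preserves the reachability of the roots and the separation within families.

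For each merged cluster $B$ put
\[g_B(v)=\max\{0,R-\dist(v,B)\},\qquad g=\sum_Bg_B,\qquad f_B=m\,g_B/g.\]
We have $g\ge R$. If $u$ and $v$ are adjacent, then at most one cluster of each family has $g_B(u)+g_B(v)>0$, so $|g(u)-g(v)|\le a$ and
\begin{equation}\label{eq:lip}
|f_B(u)-f_B(v)|\le m(a+1)/R=1.
\end{equation}
At each vertex the functions $f_B$ sum to $m$, and at most $a$ of them are positive.

The support of $f_B$ lies within distance $3R'$ of the root of $B$, so it has at most $L=\min\{n,(k\Delta)^{3R'}\}$ vertices. If two supports meet, then the smaller of the two roots is $6R'$-reachable from the larger. List the clusters in increasing order of their roots. Then each support meets at most $aD_{6R'}$ earlier supports.

\medskip\noindent{\em Constraints.}
Let $i:V(\cG)\to[b]$ be any proper coloring of $\partial\cG$; we will specify it later. Define
\[A_v=\{(B,j): j\in\mathbb Z,\ 1\le j\le f_B(v)+i(v)-b-1\}.\]
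Then $m-w\le|A_v|\le m$, and every element lies in $A_v$ for at most $L$ vertices $v$. Fix a list of $(b+1)w$ further elements, called {\em padding}, and obtain $S_v$ from $A_v$ by adding the first $d_{i(v)}-|A_v|$ of them. The number added is between $i(v)w$ and $(i(v)+1)w$. Together with \eqref{eq:lip}, this gives $S_u\subset S_v$ whenever $u,v$ are adjacent and $i(u)<i(v)$.

Let $X$ consist of the elements of the sets $S_v$ and one more element $x_v$ for each vertex $v$. For each edge $e$ take the constraint
\[\bigcup_{v\in e}\big(S_v\cup\{x_v\}\big).\]
Order $X$ by listing first the padding, then the elements $(B,j)$ in the order of the clusters, and finally the elements $x_v$ in the vertex order for $R=1$.

Two elements $(B,j)$ and $(B',j')$ can be linked only if they lie in a common set $A_v$, in which case the supports of $f_B$ and $f_{B'}$ meet. If $(B,j)$ is linked to $x_v$, then $f_B\ge2$ at $v$ or at a neighbor of $v$, so $f_B(v)>0$. Hence every element is linked to at most
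\[D^*=(b+1)w+am(D_{6R'}+1)+D_1\]
earlier ones, whatever the choice of $i$.

\medskip\noindent{\em The host.}
Fix $N\ge D^*+d+2$ so large that
\[\frac{Nd+k}{(m-w)(N-d)-1}\le1+\eps.\]
Let $q$ be the least prime with $q^{(m-w)(N-d)-1}\ge n$, and put $p=qL$. The vertices of $\cH$ are the pairs $(W,\lambda)$, where $W$ is a subspace of $\F_q^N$ with dimension in $\{d_1,\dots,d_b\}$ and $\lambda\in[p]$. A set of $k$ vertices is an edge if their subspaces are distinct and form a chain. Then
\[|E(\cH)|\le2^bq^{Nd}p^k=O(L^kn^{1+\eps}),\]
which is at most $\Delta^Cn^{1+\eps}$ for a suitable constant $C$.

Consider any $r$-coloring of $\cH$. A flag and a tuple $\lambda\in[p]^b$ determine a complete $k$-graph on $b$ vertices of $\cH$: pair the subspace of dimension $d_j$ with $\lambda_j$. Put $\alpha=1/(r2^b)$. There are a color, say blue, and a $t$-set $I\subseteq[b]$ such that the vertices indexed by $I$ form a blue clique for at least an $\alpha$ fraction of the pairs (flag, $\lambda$). Call these pairs blue.

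For at least an $\alpha/2$ fraction of the tuples $\lambda$, the flags that form a blue pair with $\lambda$ have density at least $\alpha/2$. Apply Proposition \ref{apartment} for each such $\lambda$. We obtain a set
\[\cB\subseteq(\F_q^N)^N\times[p]^b\]
of density at least a constant $\beta>0$, such that for every $(z,\lambda)\in\cB$, the tuple $z$ is a basis and each ordering of $z$ generates a flag that forms a blue pair with $\lambda$.

\medskip\noindent{\em The embedding.}
Choose the proper coloring $i$ to take values in $I$. Partition $\bigcup_vS_v$ greedily into classes $X_1,\dots,X_N$ with linked elements in different classes, and put $x_v$ into the class $X_{N+i(v)}$. Apply Proposition \ref{extension} to $\cB$, which has $N+b$ coordinates, with
\[Q=q^{mN+1},\qquad M=2^{D^*},\qquad\eta=\frac1{2d(mN+1)}.\]
Note that $Q\ge\max\{q^N,p\}$ and $Q^{\eta d}=q^{1/2}$. Run the greedy algorithm with random choices, stopping just before the first element $x_v$. Let $W_v$ be the span of $\{z_x:x\in S_v\}$, which has dimension $d_{i(v)}$.

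Put $h=2mN+4$, and suppose that $A_{v_1},\dots,A_{v_h}$ are pairwise disjoint. If $W_{v_1}=\dots=W_{v_h}$, then at least $(h-1)(m-w)$ elements outside $S_{v_1}$ receive vectors in $W_{v_1}$. By \eqref{eq:spread}, the probability that this happens for some such $h$-tuple is at most
\[n^h\,q^{h/2}\,q^{-(h-1)(m-w)(N-d)}\le n\,q^{1-h/2}\le1/q.\]
Fix an outcome in which it does not happen. Each $A_v$ meets at most $mL$ of the sets $A_u$, so among any $hmL$ vertices there are $h$ whose sets are pairwise disjoint. Thus each subspace equals $W_v$ for fewer than $hmL$ vertices $v$.

Now resume the algorithm. At each element $x_v$, the number of available values is at least $Q^{-\eta}p\ge q^{1/2}L>hmL$. So we can choose its value $\lambda_v$ in such a way that the map $v\mapsto(W_v,\lambda_v)$ is injective.

Finally, let $e$ be an edge of $\cG$. The values on its constraint extend to some $(z,\lambda)\in\cB$. The sets $S_v$ with $v\in e$ form a chain, so some ordering of $z$ generates a flag containing all the subspaces $W_v$ with $v\in e$. This flag forms a blue pair with $\lambda$, and the image of $e$ lies in the corresponding blue clique. We have found a blue copy of $\cG$.
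\end{proof}

\section{Proof of Theorem \ref{lower}}

We apply the counting argument of R\"odl and Szemer\'edi \cite{RS} to trees whose leaves are joined by long paths.

\begin{proof}[Proof of Theorem \ref{lower}]
For large $j$, put $\ell=\lceil\sqrt j\rceil$ and $a=\lfloor2^j/\ell\rfloor$. Fix distinct leaves $u_1,\dots,u_a,v_1,\dots,v_a$ of the complete binary tree of depth $j$. For a permutation $\pi$ of $[a]$, join each $u_i$ to $v_{\pi(i)}$ by a new path of length $\ell$. Then enlarge every edge by $k-2$ new vertices. The resulting $k$-graph $\cG_\pi$ has maximum degree $3$ and at most $3\cdot2^j$ edges. Let $\cG_j$ be the disjoint union of all $a!$ hypergraphs $\cG_\pi$.

The family of all $\cG_j$ is hyperfinite. Indeed, given $U\subseteq V(\cG_j)$, delete one internal vertex from each added path that lies entirely in $U$. This removes at most $|U|/\ell$ vertices. In what remains of $(\partial\cG_j)[U]$, every block has at most $k$ vertices. Such graphs have balanced separators of bounded size, and so form a hyperfinite family. For a given $\delta$, this deals with all $j$ such that $\ell\ge2/\delta$, and only finitely many other values of $j$ remain.

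Fix a constant $C$, let $n=|V(\cG_j)|$, and let $\cH$ be a $k$-graph with at most $Cn$ edges and no isolated vertices. Put $L=7k^2C$. The set $Y$ of vertices of $\cH$ of degree more than $L$ has size at most $n/(7k)$.

Consider the copies of the hypergraphs $\cG_\pi$ in $\cH-Y$ in which the root of the tree has a prescribed image. The images of the tree, and of the added paths traced from the leaves $u_i$, can be chosen in at most $(kL)^{3\cdot2^j}$ ways, and they determine $\pi$. Since $\cH$ has at most $kCn$ vertices, there is a $\pi$ for which the set $Y'$ of possible images of the root satisfies
\[|Y'|\le kCn\,\frac{(kL)^{3\cdot2^j}}{a!}.\]
As $\log a!=\Omega(2^j\sqrt j)$, this is at most $n/(7k)$ for large $j$.

Color an edge of $\cH$ red if it meets $Y\cup Y'$, and blue otherwise. There is no blue copy of $\cG_\pi$, and hence none of $\cG_j$. The red edges are covered by at most $2n/(7k)$ vertices. On the other hand, $\cG_j$ has at least $n/k$ edges and maximum degree $3$, so covering its edges takes at least $n/(3k)$ vertices. Thus there is no red copy of $\cG_j$ either, and $\hat R(\cG_j)>Cn$.
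\end{proof}

\end{document}
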